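\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\rs}{\hat{\mathbb{C}}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\gf}{\mathsf{g}}
\newcommand{\hf}{\mathsf{h}}
\newcommand{\e}{\epsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Ext}{Ext}
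\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tl}{tl}
\DeclareMathOperator{\len}{length}

\title[Projective structures with arbitrary holonomy]{The distribution of complex projective structures with arbitrary holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rho$ be the holonomy of a complex projective structure on a closed surface of genus at least two. It may be indiscrete or unfaithful. We prove that almost every measured lamination is realized by a $\rho$-equivariant pleated surface. We deduce that the projective structures with holonomy $\rho$ are distributed like the multiloops on the surface: near almost every direction, their bending laminations form a slightly perturbed translate of the lattice of $2\pi$-weighted multiloops, and after rescaling they equidistribute with respect to Thurston measure. It also follows that $\rho$ is Schottky on the complement of almost every simple closed curve.
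\end{abstract}

\maketitle

\section{Introduction}

We fix a closed oriented surface $S$ of genus $g\geq 2$. By the theorem of Gallo, Kapovich and Marden \cite{GKM}, the holonomy representations of complex projective structures on $S$ are the non-elementary homomorphisms $\rho\colon\pi_1(S)\to\PSL(2,\C)$ that lift to $\SL(2,\C)$. For each such $\rho$, the set $\PP_\rho$ of marked projective structures with holonomy $\rho$ is infinite and discrete. The problem of describing it appears in \cite{Hejhal}, \cite{Hubbard} and \cite[\S 12.1]{GKM}. In this paper we determine its large-scale distribution for every $\rho$.

Complete descriptions are known for two kinds of discrete groups. When $\rho$ is quasifuchsian (Goldman \cite{Goldman}), or maps onto a Schottky group of rank $g$ (Baba \cite{Baba12}), each member of $\PP_\rho$ is a $2\pi$-grafting of a uniformizable structure along a multiloop. Both proofs rest on the domain of discontinuity, which is empty for a general $\rho$.

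A language that applies to all $\rho$ is given by {\it Thurston coordinates}. They identify a projective structure $C$ with a pair $(\tau(C),L(C))\in\TT\times\ML$, consisting of a hyperbolic structure and a measured lamination along which it is bent. In these coordinates Goldman's theorem reads as follows.

\begin{theorem}[Goldman \cite{Goldman}]\label{goldman}
If $\rho$ is the holonomy of a hyperbolic structure $\tau$, then $\PP_\rho$ consists of the pairs $(\tau,2\pi M)$, where $M$ ranges over all multiloops.
\end{theorem}

The multiloops are the integer points of $\ML$, and the Thurston measure $\mu$ is the scaling limit of their counting measure. Our main result says that this part of the picture holds for every holonomy.

\vskip 2mm
\noindent{\bf Theorem \ref{main}.}
{\it Let $\rho$ be the holonomy of a projective structure on $S$. Then $\mu$-almost every $L\in\ML$ is realized by a unique $\rho$-equivariant pleated surface. If $\tau_\rho(L)\in\TT$ denotes its hyperbolic structure, then
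$$\lim_{R\to\infty}\frac{1}{R^{6g-6}}\sum_{C\in\PP_\rho}\chi\Big(\tau(C),\frac{L(C)}{2\pi R}\Big)=\int_{\ML}\chi(\tau_\rho(L),L)\,d\mu(L)$$
for every compactly supported continuous function $\chi$ on $\TT\times\ML$.}
\vskip 2mm

For instance, fix $X_0\in\TT$, and count those $C\in\PP_\rho$ for which $L(C)$ has $X_0$-length at most $2\pi R$ and $\tau(C)$ lies within distance $r$ of $X_0$. For all but countably many $r$, their number is $(c_r+o(1))R^{6g-6}$. As $r\to\infty$, the constant $c_r$ increases to $\mu\{\len_{X_0}\leq1\}$. This limit does not depend on $\rho$, and it is the constant that counts multiloops.

More precisely, in a cone around almost every lamination, the $L(C)$ are small perturbations of the points of a translated lattice, one for each point. The structures in this cone are all graftings of a single structure (Theorem \ref{lattice}).

The heart of the paper is the first assertion of Theorem \ref{main}. Let $\UU_\rho$ be the set of nonzero $L\in\ML$ such that a $\rho$-equivariant map $\h^2\to\h^3$ takes the geodesics not crossing $L$ to uniform quasigeodesics.

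\vskip 2mm
\noindent{\bf Theorem \ref{realized}.}
{\it For every non-elementary $\rho\colon\pi_1(S)\to\SL(2,\C)$, the open set $\UU_\rho$ has full Thurston measure.}
\vskip 2mm

\noindent{\bf Corollary \ref{schottky}.}
{\it Among the simple closed curves $\gamma$ of a given topological type and of length at most $R$, the proportion for which $\rho$ maps the fundamental group of each component of $S\sm\gamma$ isomorphically onto a Schottky group tends to $1$ as $R\to\infty$. The same holds for pants decompositions.}
\vskip 2mm

{\it Remark:} The existence of one pants decomposition into Schottky pieces is the main step in \cite{GKM}. Theorem \ref{realized} is false for some non-elementary representations into $\PSL(2,\C)$ that do not lift; see the end of \S\ref{sRealize}.

For arbitrary $\rho$, the earlier global results on the distribution of $\PP_\rho$ concern density. Baba showed that $\PP_\rho$ has dense image in the space of projective measured laminations \cite{Baba17}, so that $\UU_\rho$ is dense. Baba and Gupta showed that it has dense image in moduli space \cite{BG}. Baba also proved that structures with nearly parallel bending laminations are related by grafting \cite{Baba15}, and that all of $\PP_\rho$ is connected by graftings and ungraftings when $\rho$ is purely loxodromic \cite{Baba17}. We do not address this connectivity problem.

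For Schottky holonomy, Theorem \ref{realized} contains Kerckhoff's theorem that the limit set of the meridians of a handlebody has measure zero \cite{Kerckhoff}. Ghazouani and Martin-Baillon \cite{GMB} define the {\it spectrum} of $\rho$ as the set of measured laminations along which its Lyapunov exponent vanishes. They study it on the once-punctured torus and raise questions about closed surfaces. By Theorem \ref{realized}, the spectrum of every non-elementary representation of $\pi_1(S)$ into $\SL(2,\C)$ lies in a closed null set.

Theorem \ref{main} gives no upper bound for the number of structures whose coordinate $\tau(C)$ leaves every compact set as $R\to\infty$. Thus it proves only the lower bound in the following question.

\begin{question}
Is the number of all $C\in\PP_\rho$ with $\len_{X_0}L(C)\leq2\pi R$ asymptotic to the number of multiloops of length at most $R$?
\end{question}

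{\it Outline of the proof of Theorem \ref{main}.}
Suppose that the complement of $\UU_\rho$ has positive measure. Following a Teichm\"uller geodesic toward a typical point of it, we obtain mapping classes $\phi_n$ such that $\UU_{\rho\circ\phi_n}$ shrinks in measure to nothing (Lemma \ref{zoom}). This is impossible if $\rho\circ\phi_n$ diverges without approaching the elementary representations too quickly (\S\ref{sDegenerate}). To see this, we pass to a limit over a valued field, in the manner of Morgan and Shalen \cite{MS}, and embed the field of coefficients of the limit back into $\C$ in order to apply \cite{GKM}.

We control $\rho\circ\phi_n$ through the energy of equivariant harmonic maps. Its reciprocal is plurisuperharmonic on $\TT$, by a theorem of Kim, Wan and Zhang \cite{KWZ} that sharpens one of Toledo \cite{Toledo}. We deduce that the energy grows exponentially, on average, along Teichm\"uller geodesics (\S\ref{sGrowth}). The idea of extracting growth from a Laplacian on Teichm\"uller disks comes from the work of Kontsevich and Forni on the Hodge norm \cite{Forni}. Exponential growth in turn limits how close $\rho\circ\phi_n$ can be to an elementary representation (\S\ref{sRealize}). Finally we locate the structures near a realized lamination, using Bonahon's shear-bend coordinates (\S\ref{sLattice}).

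\section{Conventions and terminology}

\begin{itemize}
\item $\Gamma=\pi_1(S)$, and $\Sigma$ is a finite symmetric generating set containing $1$. We fix a hyperbolic structure $X_0$ on $S$, with universal cover $\h^2$.
\item A {\it representation} is a homomorphism $\Gamma\to\SL(2,\C)$. It is {\it non-elementary} if it has no finite orbit in $\h^3\cup\rs$. We always choose a lift of a holonomy representation to $\SL(2,\C)$.
\item $o\in\h^3$ is the fixed point of ${\rm SU}(2)$, and $\tl$ is translation length in $\h^3$.
\item A {\it loop} is an essential simple closed curve. A {\it multiloop} is a finite, possibly empty, union of disjoint loops, which may be parallel.
\item $\TT$ carries the Teichm\"uller distance $d$, and $\Mod$ is the mapping class group. We write $\rho\phi$ for the composition of $\rho$ with an automorphism representing $\phi\in\Mod$.
\item $|L|$ is the support of $L\in\ML$. A geodesic lamination is {\it maximal} if its complementary regions are ideal triangles. We call $L$ {\it generic} if $|L|$ is maximal, minimal and uniquely ergodic. Almost every $L$ is generic \cite{Masur82}.
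\item $A\lesssim B$ means that $A\leq cB$ for a constant $c$, and $A\asymp B$ means that $A\lesssim B\lesssim A$.
\end{itemize}

\section{Preliminaries}

\subsection{Thurston coordinates}\label{sThurston}
(See \cite{KT,KP}.) The map $C\mapsto(\tau(C),L(C))$ is a homeomorphism onto $\TT\times\ML$. In particular the holonomy $\Hol(\tau,L)$ depends continuously on $(\tau,L)$.

Let $C$ have coordinates $(\tau,L)$, holonomy $\rho$ and developing map $f\colon\tilde C\to\rs$. Bending the universal cover of $\tau$ along $L$ gives a $\rho$-equivariant pleated surface $\beta\colon\h^2\to\h^3$, which is an isometric embedding on each leaf and each complementary region. There is an equivariant {\it collapsing map} $\kappa\colon\tilde C\to\h^2$. Its fibers are points, except over leaves carrying an atom, where they are arcs.

A point $x\in\tilde C$ determines continuously a unit vector $\mathbf n(x)$ at $\beta(\kappa(x))$, normal to a support plane of $\beta$ and pointing at $f(x)$. Moreover $x$ lies in an open disk $\mathcal D(x)\subset\tilde C$, its {\it maximal disk}. The map $f$ takes $\mathcal D(x)$ homeomorphically onto the set of endpoints of the rays from $\beta(\kappa(x))$ that make an acute angle with $\mathbf n(x)$.

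\subsection{Realized laminations}
Choose a bounded fundamental domain for $\Gamma$ in $\h^2$, and let $a_x\in\Gamma$ label the translate containing $x$. A representation $\rho$ {\it realizes} a set $\Lambda$ of complete geodesics of $X_0$ if there are $c,c'>0$ such that
$$d(\rho(a_x)o,\rho(a_y)o)\geq c\,d(x,y)-c'$$
whenever $x$ and $y$ lie on a lift of a geodesic of $\Lambda$. Any continuous equivariant map may be used in place of $x\mapsto\rho(a_x)o$.

We regard sets of geodesics as subsets of $T^1X_0$. For $L\neq0$, let $\Lambda(L)$ be the compact set of all geodesics, simple or not, that do not cross $|L|$ transversally. If $|L|$ is maximal then $\Lambda(L)=|L|$. Since transversal crossings persist, every neighborhood of $\Lambda(L)$ contains $\Lambda(L')$ for all $L'$ near $L$. By definition,
$$\UU_\rho=\{L\in\ML\sm\{0\}\mid\rho\text{ realizes }\Lambda(L)\}.$$
This is a cone, and $\UU_{\rho\phi}=\phi^{-1}\UU_\rho$.

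\begin{lemma}\label{stable}
Let $\rho_n$ be representations and $D_n\geq1$ be numbers such that $|a|=\lim d(o,\rho_n(a)o)/D_n$ exists and is finite for every $a\in\Gamma$. Let $\Lambda$ be a compact set of geodesics. Suppose that there are $c,c'>0$ with $|a_x^{-1}a_y|\geq c\,d(x,y)-c'$ whenever $x,y$ lie on a lift of a geodesic of $\Lambda$. Then $\Lambda$ has a neighborhood $N$ such that, for all large $n$, $\rho_n$ realizes the set of geodesics contained in $N$.
\end{lemma}

\begin{proof}
The spaces $(\h^3,d/D_n)$ are uniformly Gromov hyperbolic, and the maps $x\mapsto\rho_n(a_x)o$ into them are uniformly coarsely Lipschitz. Given $l>0$, choose $N$ so that each geodesic segment of length $l$ in $N$ stays within distance $1$ of a segment in $\Lambda$. Only finitely many elements $a_x^{-1}a_y$ occur along segments of length $l$. So, for large $n$, all these segments map to quasigeodesics whose constants are independent of $l$ and $n$. If $l$ is large enough in terms of these constants, the local-to-global principle for quasigeodesics \cite[Chapter 3]{CDP} gives the conclusion.
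\end{proof}

\begin{lemma}\label{U}
Let $\rho$ be non-elementary.
\begin{itemize}
\item[(i)] $\UU_\rho$ is open and nonempty.
\item[(ii)] If a multiloop $M$ lies in $\UU_\rho$, then $\rho$ maps the fundamental group of each component of $S\sm|M|$ isomorphically onto a Schottky group.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Openness follows from Lemma \ref{stable} applied to a constant sequence. By \cite{GKM} there is $C\in\PP_\rho$. Its pleated surface is isometric on each geodesic that does not cross $L(C)$. Thus either $L(C)\in\UU_\rho$, or $L(C)=0$ and $\UU_\rho=\ML\sm\{0\}$.

(ii) Let $Y\subset\h^2$ be the closure of a lift of the component. Any two points of $Y$ lie within a bounded distance of one complete geodesic contained in $Y$. Hence $\rho$ embeds the stabilizer of $Y$ quasi-isometrically in $\h^3$. It is therefore faithful on this group, with free convex cocompact image, and such an image is a Schottky group.
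\end{proof}

\subsection{Shear-bend coordinates}\label{sShear}
(See \cite{Bonahon,PH}.) Let $\nu$ be a maximal lamination. Choose a train track neighborhood of $\nu$ whose complementary regions are trigons. For an abelian group $G$, let $W(G)$ be the group of $G$-valued weights on its branches satisfying the switch conditions. The space $W(\R)$ has dimension $6g-6$. Its nonnegative vectors parametrize the measured laminations carried by the track, and on them $\mu$ is the Lebesgue measure for which $W(\Z)$ has covolume one.

Every maximal lamination $\nu'$ that is Hausdorff close to $\nu$ is carried by the track, and $W(G)$ is identified with the group of $G$-valued transverse cocycles for $\nu'$. For a cocycle $\theta$ and points $x,y\in\h^2$ off the lifted lamination, let $\theta(x,y)$ be its value on $[x,y]$. By splitting the track along $\nu$ until $[x,y]$ crosses it in ties, we see the following.

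\begin{itemize}
\item[(W)] For fixed $x,y$ off the lift of $\nu$, one integral linear function of the weights computes $\theta(x,y)$ for all $\nu'$ sufficiently close to $\nu$, and for all nearby hyperbolic structures.
\end{itemize}

A pair $(\tau,\theta)\in\TT\times W(\R/2\pi\Z)$ determines a pleated surface along $\nu$. Identify the universal cover of $\tau$ with $\h^2\subset\h^3$. For $x,y$ in different triangles of the lift of $\nu$, put
\begin{equation}\label{bend}
B(x,y)=\Big(\prod_P{\rm Rot}(l_P,\theta_P)\,{\rm Rot}(l'_P,-\theta_P)\Big)\,{\rm Rot}(l_y,\theta(x,y)).
\end{equation}
Here $P$ runs, in order, over the triangles separating $x$ from $y$. The sides of $P$ facing $x$ and $y$ are $l_P$ and $l_P'$, and $\theta_P$ is the value of $\theta$ from $x$ to $P$. The geodesic $l_y$ is the side facing $x$ of the triangle containing $y$, and ${\rm Rot}$ denotes rotation about these consistently oriented geodesics. Disjoint geodesics passing close to each other are nearly parallel. Hence, for $x,y$ in a fixed compact set, the factor indexed by $P$ differs from the identity by $O(\len(P\cap[x,y]))$, whatever the angles are.

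The pleated surface is the identity on the triangle of $x$, and it is $B(x,y)$ on the triangle of $y$. Its holonomy is $a\mapsto B(x,ay)\,a$ with $y=x$, and we denote the conjugacy class of this holonomy by $\Phi_\nu(\tau,\theta)$. If $|L|\subset\nu$, then
\begin{equation}\label{hol}
\Hol(\tau,L)=\Phi_\nu(\tau,L\bmod2\pi).
\end{equation}

\begin{theorem}[Bonahon \cite{Bonahon}; Maloni--Martone--Mazzoli--Zhang \cite{MMMZ1,MMMZ2}]\label{shearbend}
The map $\Phi_\nu$ is a homeomorphism from $\TT\times W(\R/2\pi\Z)$ onto the open set of conjugacy classes of homomorphisms $\Gamma\to\PSL(2,\C)$ that realize $\nu$. The class $\Phi_\nu(\tau,\theta)$ lifts to $\SL(2,\C)$ if and only if $\theta$ lies in the identity component of $W(\R/2\pi\Z)$, that is, in the image of $W(\R)$.
\end{theorem}

In \cite{MMMZ1} the image is described by uniform hyperbolicity of the flat bundle along the leaves of $\nu$. In rank one this is equivalent to the quasigeodesic condition above. When $\rho$ realizes $\nu$, we write $(\tau_\nu,\theta_\nu)=\Phi_\nu^{-1}(\rho)$. If $L\in\UU_\rho$ has maximal support, we put $\tau_\rho(L)=\tau_{|L|}$.

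\subsection{The Teichm\"uller flow}\label{sFlow}
Let $\pi\colon\QQ\to\TT$ be the bundle of unit area quadratic differentials. The group $\SL(2,\R)$ acts on $\QQ$, and its orbits project to the Teichm\"uller disks, which are holomorphic. Let $\gf_t$ and $\hf_s$ be the geodesic and horocycle flows, with $\gf_t\hf_s=\hf_{e^{2t}s}\gf_t$.

Let $F(q),L(q)\in\ML$ correspond to the two foliations of $q$, labeled so that $F(\gf_tq)=e^{-t}F(q)$ and $L(\gf_tq)=e^tL(q)$. Both have extremal length one on $\pi(q)$. The map $q\mapsto(F(q),L(q))$ is a homeomorphism onto the set of filling pairs with intersection number one \cite{GM}. The {\it leaf} of $q$ is $\{q'\mid F(q')=F(q)\}$. It carries the measure
$$\mu_q(A)=\mu\{sL(q')\mid q'\in A,\ 0<s\leq1\}.$$
Put $\delta(q)=d(\pi(q),\Mod\cdot X_0)$. We use the following standard facts.

\begin{itemize}
\item[(T1)] The Masur--Veech measure $m$ is obtained by integrating the measures $\mu_q$ against $d\mu(F)$. It is invariant under $\SL(2,\R)$ and $\Mod$, and it is finite on $\QQ/\Mod$ \cite{Masur82}.
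\item[(T2)] The geodesics $t\mapsto\pi(\gf_tq')$, with $q'$ in a given leaf, cover $\TT$ \cite{HM}.
\item[(T3)] If $F(q)=F(q')$ is generic, then $d(\pi(\gf_{-t}q),\pi(\gf_{-t}q'))\to0$ as $t\to\infty$ \cite{Masur80}. No shift of time is needed, since $F(q)$ has the same extremal length at the two points.
\item[(T4)] For almost every $q$, we have $\delta(\gf_{-t}q)=o(t)$ as $t\to\infty$ \cite{Masur93}.
\end{itemize}

\subsection{Displacement}
The {\it displacement} of a representation is
$$D(\rho)=\inf_{x\in\h^3}\max_{s\in\Sigma}d(x,\rho(s)x).$$

\begin{lemma}\label{D}
(i) There is a finite set $\cA$ of loops such that, for all $\rho$, we have $D(\rho)\lesssim1+\max_{\gamma\in\cA}\tl\rho(\gamma)$.

(ii) Each $\phi\in\Mod$ is represented by an automorphism taking the elements of $\Sigma$ to words of length $\lesssim e^{2d(X_0,\phi X_0)}$.
\end{lemma}

\begin{proof}
(i) We have $D(\rho)\leq\max_{s,s'\in\Sigma}\tl\rho(ss')+O(1)$ by the Bochi-type inequality for hyperbolic spaces \cite{BF}. Resolving self-intersections with the identity $\tr AB+\tr AB^{-1}=\tr A\tr B$, we can write each $\tr\rho(ss')$ as a fixed polynomial in traces of loops. Since $\tl A=2\log^+|\tr A|+O(1)$, the loops that occur form a suitable $\cA$.

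(ii) The class $\phi$ contains a $K$-quasiconformal map of $X_0$ with $K=e^{2d(X_0,\phi X_0)}$. Its lifts to $\h^2$ are $(K,K\log4)$-quasi-isometries \cite{EMM}. Use a lift that moves a base point by at most the diameter of $X_0$.
\end{proof}

\section{Degenerations that stay away from elementary representations}\label{sDegenerate}

We first define a quantity that measures how far a representation is from preserving a point or a pair of points of $\rs$. Each $a\in\Gamma$ gives a $3\times3$ matrix $\Ad\rho(a)$ whose entries are regular functions of $\rho\in{\rm Hom}(\Gamma,\SL(2,\C))$. The ring of regular functions is Noetherian. So the module spanned by these matrices is generated by those with $a$ in a finite set $\mathcal B\subset\Gamma$, which we take to contain $1$. Regarding matrices as vectors in $\C^9$, put
$$\Delta(\rho)=\max_{b_1,\dots,b_9\in\mathcal B}\big|\det(\Ad\rho(b_1),\dots,\Ad\rho(b_9))\big|.$$
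This number is invariant under conjugation. By Burnside's theorem, it is positive exactly when $\Ad\rho$ is irreducible, that is, when $\rho$ preserves no point or pair of points of $\rs$.

\begin{lemma}\label{Delta}
There is $c>0$ such that, for all $\rho$ and all $\phi\in\Mod$,
$$\log\Delta(\rho\phi)\leq\log\Delta(\rho)+c\,e^{2d(X_0,\phi X_0)}(1+D(\rho)).$$
\end{lemma}

\begin{proof}
Conjugate $\rho$ so that the entries of $\rho(s)$, $s\in\Sigma$, are at most $e^{1+D(\rho)}$ in modulus. For $s\in\Sigma$ and $b\in\mathcal B$, the matrix $\Ad\rho(sb)$ is a combination of the matrices in $\Ad\rho(\mathcal B)$, with coefficients that are fixed polynomials in these entries. By induction, a word of length $k$ gives a combination with coefficients at most $e^{c'k(1+D(\rho))}$. Apply this to the elements $\phi(b)$, using Lemma \ref{D} (ii), and expand the determinants multilinearly.
\end{proof}

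\begin{proposition}\label{degenerate}
Let $\rho_n$ be representations with $D(\rho_n)\to\infty$, and suppose that $\log\Delta(\rho_n)\geq-A\,D(\rho_n)$ for a constant $A$. Then, after passing to a subsequence, there is a nonempty open set $V\subset\ML$ that is contained in every $\UU_{\rho_n}$.
\end{proposition}

\begin{proof}
Put $D_n=D(\rho_n)$. Conjugate so that $d(o,\rho_n(s)o)\leq D_n+1$ for $s\in\Sigma$. Pass to a subsequence for which $D_n\geq 1$ and $|a|=\lim d(o,\rho_n(a)o)/D_n$ exists for all $a\in\Gamma$.

{\it Step 1. A limit over a valued field.}
Choose a nonprincipal ultrafilter $\omega$. On the ring of complex sequences $z=(z_n)$ with $|z_n|\leq e^{O(D_n)}$, put $|z|_\omega=\lim_\omega|z_n|^{1/D_n}$. This is a multiplicative seminorm, and it is ultrametric because $D_n\to\infty$. The quotient by its kernel is an algebraically closed valued field $\K$. The absolute value is trivial on $\mathbb Q$, and hence on all algebraic numbers.

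The $\rho_n$ define a homomorphism $\sigma\colon\Gamma\to\SL(2,\K)$. We have $|a|=2\log\|\sigma(a)\|$, where $\|\cdot\|$ is the largest absolute value of an entry. By the hypothesis on $\Delta$, one of the determinants defining $\Delta$ is nonzero for $\sigma$.

For a fixed $\psi\in\Mod$ we have $D_n\lesssim D(\rho_n\psi)$, since each generator is a word in $\psi(\Sigma)$. Therefore Lemma \ref{D} (i) shows that
\begin{equation}\label{big}
\text{for each $\psi\in\Mod$, some $\gamma\in\psi\cA$ has $|\tr\sigma(\gamma)|_\omega>1$.}
\end{equation}

{\it Step 2. A loop with nondegenerate complement.}
Let $k\subset\K$ be the algebraic closure of the field generated over $\mathbb Q$ by the entries of $\sigma(\Gamma)$. It is countable. By (\ref{big}), some trace of $\sigma$ is transcendental, so there is a field embedding $\iota\colon k\to\C$ taking this trace to a non-real number. The representation $\rho'=\iota\circ\sigma$ has a loxodromic element and satisfies $\Delta(\rho')>0$. Hence it is non-elementary, and $\UU_{\rho'}$ is a nonempty open cone by Lemma \ref{U} (i).

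Attracting laminations of pseudo-Anosov classes are dense. So a high power $\psi$ of a suitable pseudo-Anosov class satisfies $\psi\cA\subset\UU_{\rho'}$. By (\ref{big}), there is then a loop $\gamma\in\UU_{\rho'}$ such that $\sigma(\gamma)$ has an eigenvalue $z$ with $|z|_\omega>1$.

{\it Step 3. A lamination realized in the limit.}
Let $L_0$ be generic, and let $L_j$ be its image under the $j$-th power of the Dehn twist along $\gamma$. The loop $\gamma$ cuts $|L_0|$ into arcs, which fall into finitely many isotopy classes in $S\sm\gamma$. Twisting only drags their endpoints along $\gamma$. Thus $|L_j|$ converges in the Hausdorff topology to a lamination $\nu$ consisting of $\gamma$ and finitely many leaves, each spiraling onto $\gamma$ at both ends.

Let $l$ be a lift of a spiraling leaf. It joins the attracting fixed points of two conjugates $a,b$ of $\gamma^{\pm1}$, whose axes are distinct boundary components of one lift of a component of $S\sm\gamma$. By Lemma \ref{U} (ii), $\rho'(a)$ and $\rho'(b)$ are non-commuting elements of a Schottky group, so they have no common eigenline. The same is then true of $\sigma(a)$ and $\sigma(b)$.

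Let $P$ and $P'$ be the spectral projections of $\sigma(a)^{-1}$ and $\sigma(b)$ for the eigenvalue $z$. Then $PP'\neq0$, and $P\sigma(a^{-i}b^j)P'=z^{i+j}PP'$. Therefore, for $i,j\geq0$,
$$|a^{-i}b^j|\geq2(i+j)\log|z|_\omega-O(1).$$
For $x\in l$, the element $a_x$ lies within a bounded word distance of $\{a^i\}_{i\geq0}\cup\{b^j\}_{j\geq0}$. So the inequality required in Lemma \ref{stable} holds along $l$, and also along the axis of $a$. As $\nu$ has finitely many leaves, Lemma \ref{stable} applies to $\Lambda=\nu$ and gives an open neighborhood $N$.

For large $j$ we have $\Lambda(L_j)=|L_j|\subset N$. Then $\Lambda(L)\subset N$ for all $L$ in a neighborhood $V$ of $L_j$, and $V\subset\UU_{\rho_n}$ for all large $n$.
\end{proof}

\section{The energy of a representation}

Let $\rho$ be non-elementary. For $X\in\TT$, let $E_\rho(X)$ be the least energy $\int_X|u_z|^2\,dx\,dy$ of a $\rho$-equivariant map $u$ from the universal cover of $X$ to $\h^3$. It is positive, and it is attained by a unique harmonic map \cite{Donaldson,Corlette}. The image of this map lies in no geodesic, so the second variation is positive definite. By the implicit function theorem, the harmonic map and $E_\rho$ depend smoothly on $X$. We have $E_\rho(\phi X)=E_{\rho\phi}(X)$ and, uniformly in $\rho$,
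\begin{gather}
|\log E_\rho(X)-\log E_\rho(Y)|\leq2d(X,Y),\label{E1}\\
E_\rho(X_0)\asymp D(\rho)^2,\label{E2}\\
(\tl\rho(\gamma))^2\leq4\Ext_X(\gamma)\,E_\rho(X)\quad\text{for every loop }\gamma.\label{E3}
\end{gather}
Indeed, (\ref{E1}) is the quasiconformal distortion of energy. The upper bound in (\ref{E2}) comes from a piecewise geodesic map on a one-vertex triangulation. The lower bound comes from Bochner's inequality, which bounds the energy density of a harmonic map by a multiple of its integral. Finally (\ref{E3}) is the length-area inequality on an annulus around $\gamma$.

\begin{theorem}[Kim--Wan--Zhang \cite{KWZ}]\label{super}
The function $1/E_\rho$ is plurisuperharmonic on $\TT$.
\end{theorem}

The theorem is stated in \cite{KWZ} for maps into a manifold, so we include the computation for equivariant maps.

\begin{proof}
Let $\zeta$ be a smooth Beltrami differential on $X$. Write $(\cdot,\cdot)$ for the Hermitian $L^2$ product. The energy of $u$ for the complex structure given by $t\zeta$ is
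$$\int\frac{|u_{\bar z}-t\zeta u_z|^2}{1-|t\zeta|^2}\,dx\,dy=\|u_z\|^2-2\,{\rm Re}\big(t(\zeta u_z,u_{\bar z})\big)+2|t|^2\|\zeta u_z\|^2+O(|t|^3).$$
Now let $u$ be the family of harmonic maps. At $t=0$, put $Y=\partial u/\partial t$, $\alpha=\zeta u_z$ and $\eta=\nabla_{\bar z}Y$. Since $u$ is a critical point,
$$E_t=-(\alpha,u_{\bar z}),\qquad E_{t\bar t}=2\|\alpha\|^2-2(\alpha,\eta).$$
Differentiating the criticality condition in $t$ shows that the second variation of energy, evaluated on $(Y,\bar Y)$, equals $2(\alpha,\eta)$. In curvature $-1$, the formula of Micallef and Moore \cite{MM} gives this second variation as $2\|\eta\|^2+2\|Y\wedge u_z\|^2$. Thus $\|\eta\|^2\leq(\alpha,\eta)$.

Harmonicity gives $(\eta,u_{\bar z})=0$. Write $\alpha=\alpha_0+\alpha_1$, with $\alpha_0\in\C u_{\bar z}$ and $\alpha_1\perp u_{\bar z}$. Then $\|\eta\|^2\leq(\alpha_1,\eta)\leq\|\alpha_1\|\|\eta\|$, and so $(\alpha,\eta)\leq\|\alpha_1\|^2$. Therefore $E_{t\bar t}\geq2\|\alpha_0\|^2=2|E_t|^2/E$, which says that $(1/E)_{t\bar t}\leq0$.
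\end{proof}

\begin{lemma}\label{nonconstant}
Let $\rho_n$ be non-elementary, with $\inf_n D(\rho_n)>0$. Then the functions $E_{\rho_n}/E_{\rho_n}(X_0)$ do not converge pointwise to $1$ on $\TT$.
\end{lemma}

\begin{proof}
It suffices to find a loop $\gamma$ with $D(\rho_n)\lesssim\tl\rho_n(\gamma)$ along a subsequence, since we may then apply (\ref{E2}) and (\ref{E3}) at a point $X$ where $\Ext_X(\gamma)$ is very small. If $D(\rho_n)$ is unbounded, Lemma \ref{D} (i) provides $\gamma$. Otherwise we may conjugate and assume that $\rho_n\to\rho$. As $D$ is upper semicontinuous, $D(\rho)>0$. We need a loop with $\tl\rho(\gamma)>0$.

If $\rho$ is non-elementary, any loop in $\UU_\rho$ will do. Suppose that $\rho$ is elementary. It fixes no point of $\h^3$, so it preserves a point or a pair of points of $\rs$. Choose loops $x_1,\dots,x_{2g}$ generating $\Gamma$, any two of which meet only at the base point and cross there.

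If $\rho$ fixes a point of $\rs$, then some $\rho(x_i)$ moves the horospheres centered there, since otherwise $D(\rho)=0$. This element is loxodromic. In the remaining case $\rho$ preserves a geodesic, and its action on the two ends defines a nonzero class in $H^1(S;\Z/2)$. Since $\Mod$ acts transitively on such classes, we may assume that every $\rho(x_i)$ acts on the geodesic as a reflection. These reflections have no common fixed point. Hence some $x_ix_j$ with $i\neq j$, which is represented by a loop, acts as a nontrivial translation.
\end{proof}

\section{Growth of energy along Teichm\"uller geodesics}\label{sGrowth}

In this section $p\geq0$ is a bounded Borel function on $\QQ$, with compact support and $\int p\,dm=1$. Let $m_T$ be the distribution of $\gf_tq$, where $q$ has distribution $p\,m$ and $t$ is uniform in $[0,T]$. Its density is $p_T=\frac1T\int_0^Tp\circ\gf_{-t}\,dt$. Since $\Mod$ acts properly, every compact set $A\subset\QQ$ and every $\Mod$-invariant function $w\geq0$ satisfy
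\begin{equation}\label{fold}
\int_Aw(\gf_tq)\,dm(q)\leq c_A\int_{\QQ/\Mod}w\,dm\qquad(t\in\R).
\end{equation}
In particular, an invariant set of small measure in $\QQ/\Mod$ has small $m_T$-measure, uniformly in $T$.

Fix a non-elementary $\rho$. Put $v=\log E_\rho\circ\pi$, and let $v'$ be its derivative along $\gf_t$. The aim of this section is to prove:

\begin{proposition}\label{growth}
$\displaystyle\liminf_{T\to\infty}\int v'\,dm_T>0$.
\end{proposition}

The next lemma takes the place of the Lebesgue density theorem. It says that a function which is small on average for $m_T$ is, in the limit, small on a whole leaf.

\begin{lemma}\label{zoom}
Let $T_n\to\infty$. Let $G_n\subset\QQ$ be Borel sets with $\inf_nm_{T_n}(G_n)>0$, and let $\alpha\colon\QQ\to[0,1]$ be a Borel function with $\int\alpha\,dm_{T_n}\to0$. After passing to a subsequence, there are $\phi_n\in\Mod$ and $q_n\to q$ in $\QQ$ such that
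\begin{itemize}
\item[(i)] $\phi_nq_n\in G_n$, and $F(q)$ is generic;
\item[(ii)] for $\mu_q$-almost every $q'$ in the leaf of $q$, there are $q_n'\to q'$ such that $L(q_n')$ is a multiple of $L(q')$ and $\alpha(\phi_nq_n')\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $r>0$, let $\Pi_r$ be the set of pairs $(q,q')$ in a common leaf such that $\delta(q)$, $\delta(q')$ and $d(\pi(q),\pi(q'))$ are at most $r$. It is symmetric and $\Mod$-invariant. Each fiber $\Pi_r(q)$ has $\mu_q$-measure at most $c_r=\mu\{\Ext_{X_0}\leq e^{4r}\}$. By (T1), the measure $d\mu_q(q')\,dm(q)$ is symmetric in $q$ and $q'$. Hence the seminorm
$$J(b)=\iint_{\Pi_r}|b(q)-b(q')|\,d\mu_q(q')\,dm(q)$$
is at most $2c_r\|b\|_{L^1(m)}$.

We claim that $J(b\circ\gf_{-t})\to0$ as $t\to\infty$, for every $b\in L^1(m)$. The formula $d_\QQ(q,q')=d(\pi(q),\pi(q'))+d(\pi(\gf_1q),\pi(\gf_1q'))$ defines a $\Mod$-invariant metric inducing the topology of $\QQ$. By density, we may assume that $b$ is Lipschitz, with compact support $A$. By symmetry,
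$$J(b\circ\gf_{-t})\lesssim\int_{\gf_tA}w_t\,dm,\qquad w_t(q)=\int_{\Pi_r(q)}\min\{1,d_\QQ(\gf_{-t}q,\gf_{-t}q')\}\,d\mu_q(q').$$
The functions $w_t$ are $\Mod$-invariant and bounded by $c_r$, and they tend to zero almost everywhere by (T3). The claim follows from (\ref{fold}) and dominated convergence.

Averaging in $t$ gives $J(p_T)\to0$. Therefore
$$\int\!\!\int_{\Pi_r(q)}\alpha\,d\mu_q\,dm_{T_n}(q)\leq J(p_{T_n})+c_r\int\alpha\,dm_{T_n}\longrightarrow0.$$
The left side still tends to zero for some sequence $r=r_n\to\infty$.

By (\ref{fold}) and inner regularity, there is a compact set $K\subset\QQ$, on which $F$ is generic, such that $m_{T_n}(G_n\cap\Mod\cdot K)$ is bounded away from zero. So we can choose $q_n\in K$ and $\phi_n\in\Mod$ with $\phi_nq_n\in G_n$ and
\begin{equation}\label{small}
\int_{\Pi_{r_n}(q_n)}\alpha\circ\phi_n\,d\mu_{q_n}\longrightarrow0.
\end{equation}
Pass to a subsequence with $q_n\to q\in K$.

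For $q'$ in the leaf of $q$, let $q'_n$ be the point in the leaf of $q_n$ for which $L(q_n')$ is a multiple of $L(q')$. On each compact subset of the leaf, $q_n'$ is defined for large $n$, lies in $\Pi_{r_n}(q_n)$, and converges uniformly to $q'$. Under this correspondence $\mu_{q_n}$ has density $i(F(q_n),L(q'))^{6-6g}\to1$ with respect to $\mu_q$. By (\ref{small}), $\alpha(\phi_nq_n')\to0$ locally in measure, and so almost everywhere along a subsequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
{\it Step 1. The energy is rarely small.}
By Theorem \ref{super}, the average of $1/E_\rho$ over a circle in a Teichm\"uller disk is at most its value at the center. Let $A$ be the preimage in $\QQ$ of a closed ball in $\TT$, large enough to contain the support of $p$. Both $A$ and $m$ are invariant under rotations, so $\int_Ae^{-v}\circ\gf_t\,dm\leq\int_Ae^{-v}\,dm$ for all $t$. Hence $\int e^{-v}\,dm_T$ is bounded, and there is a constant $v_0$ with
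\begin{equation}\label{notsmall}
m_T\{v\geq v_0\}\geq1/2\quad\text{for all }T.
\end{equation}

{\it Step 2. Fluctuation forces growth.}
Let a dot denote differentiation along $\hf_s$. By (\ref{E1}), $|v'|\leq2$ and $|\dot v|\leq1$. The Teichm\"uller disk of $q$ is conformally parametrized by $s+ie^{-2t}\mapsto\pi(\gf_t\hf_sq)$. In these coordinates, the superharmonicity of $e^{-v}$ reads
\begin{equation}\label{laplace}
v''+2v'+4\ddot v\geq(v')^2+4\dot v^2.
\end{equation}
Since $v'$ is bounded, $\int v''\,dm_T=O(1/T)$. Suppose for a moment that $p$ is smooth and compactly supported in the principal stratum. Integration by parts along $\hf_s$ gives
$$\int\ddot v(\gf_tq)\,p(q)\,dm=-e^{-2t}\int\dot v(\gf_tq)\,\dot p(q)\,dm,$$
so that $\int\ddot v\,dm_T=O(1/T)$ as well. Thus (\ref{laplace}) yields
\begin{equation}\label{drift}
\liminf_{T\to\infty}\int\big(2v'-(v')^2\big)\,dm_T\geq0.
\end{equation}
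The integrand in (\ref{drift}) is bounded, so (\ref{drift}) extends to every $p$ by approximation in $L^1$.

{\it Step 3. The energy fluctuates.}
By (\ref{drift}), if the proposition fails then $\int(v')^2\,dm_{T_n}\to0$ for some $T_n\to\infty$. Put
$$\alpha(q)=\frac18\int_\R e^{-|s|}\,v'(\gf_sq)^2\,ds\in[0,1].$$
Since $\|p_T\circ\gf_s-p_T\|_{L^1}\leq2|s|/T$, we have $\int\alpha\,dm_{T_n}\to0$. By (\ref{notsmall}), Lemma \ref{zoom} applies with $G_n=\{v\geq v_0\}$ and gives $\phi_n$ and $q$. Put $\rho_n=\rho\phi_n$. By (\ref{E1}) and (\ref{E2}), $\inf D(\rho_n)>0$.

The functions $\log(E_{\rho_n}/E_{\rho_n}(X_0))$ are $2$-Lipschitz, so a subsequence converges locally uniformly to a $2$-Lipschitz function $w$ with $w(X_0)=0$. By Lemma \ref{zoom} (ii) and the definition of $\alpha$, the function $w$ is constant on the geodesic $s\mapsto\pi(\gf_sq')$ for almost every $q'$ in the leaf of $q$. By continuity this holds for every $q'$ in the leaf. The constants agree by (T3), and the geodesics cover $\TT$ by (T2). Hence $w=0$, contradicting Lemma \ref{nonconstant}.
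\end{proof}

\section{Realization of almost every lamination}\label{sRealize}

\begin{theorem}\label{realized}
For every non-elementary representation $\rho$, the open set $\UU_\rho$ has full Thurston measure.
\end{theorem}

With the notation of \S\ref{sGrowth}, the theorem follows from:

\begin{proposition}\label{good}
For large $T$ there are compact sets $G_T\subset\QQ$, with $m_T(G_T)$ bounded away from zero, that have the following property. Suppose that $T_n\to\infty$, and that $\phi_nq_n\in G_{T_n}$, where $\phi_n\in\Mod$ and $(q_n)$ is a bounded sequence in $\QQ$. Then $D(\rho\phi_n)\to\infty$, and $\log\Delta(\rho\phi_n)\geq-A\,D(\rho\phi_n)$ for a constant $A$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{realized}, assuming Proposition \ref{good}]
Suppose that the complement of $\UU_\rho$ has positive measure. By (T1), there is a compact set $Z\subset\QQ$ of positive measure on which $L(q)\notin\UU_\rho$. Let $p$ be the normalized indicator function of $Z$, and let $\alpha$ be the indicator function of $\{q\mid L(q)\in\UU_\rho\}$. Since $\UU_\rho$ is a cone, $\int\alpha\,dm_T=0$ for all $T$.

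Apply Lemma \ref{zoom} to $\alpha$ and the sets $G_T$. We obtain $\phi_n$ such that almost every $L\in\ML$ lies outside $\phi_n^{-1}\UU_\rho=\UU_{\rho\phi_n}$ for all large $n$. By Proposition \ref{good}, the sequence $\rho\phi_n$ satisfies the hypotheses of Proposition \ref{degenerate}. So a nonempty open set lies in infinitely many of the sets $\UU_{\rho\phi_n}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
By Proposition \ref{growth}, there is $\lambda>0$ such that
$$\int\big(v(\gf_Tq)-v(q)\big)\,p(q)\,dm\geq2\lambda T$$
for large $T$. As in Pliss's lemma, call $t$ a {\it record time} of $q$ if
$$v(\gf_{t-s}q)\leq v(\gf_tq)-\lambda s\qquad(0\leq s\leq t).$$
The running maximum of $v(\gf_tq)-\lambda t$ increases only at record times, and at rate at most $2$. So the record times in $[0,T]$ have measure at least $\frac12(v(\gf_Tq)-v(q)-\lambda T)$. For $(q,t)$ distributed as in the definition of $m_T$, the probability that $t$ is a record time of $q$ is therefore at least $\lambda/2$.

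Put $\e=\lambda/20$. By (T4) and (\ref{fold}), there is $A_0$, independent of $T$, such that
\begin{equation}\label{tempered}
\delta(\gf_{t-s}q)\leq A_0+\e s\qquad(s\geq0)
\end{equation}
with probability at least $1-\lambda/8$. Let $G_T$ be the set of points $\gf_tq$ such that $q$ is in the support of $p$, $t\in[\lambda T/8,T]$ is a record time of $q$, and (\ref{tempered}) holds. Then $G_T$ is compact and $m_T(G_T)\geq\lambda/4$.

Now write $\phi_nq_n=\gf_tq$ in this way. The constants below do not depend on $n$. For $j=0,\dots,k$, where $k=\lfloor t\rfloor$, choose $\psi_j\in\Mod$ with
$$d(\psi_jX_0,\pi(\gf_{t-j}q))\leq\e j+O(1).$$
We can take $\psi_0=\phi_n$ and $\psi_k=1$. Put $D_j=D(\rho\psi_j)$. The record property, together with (\ref{E1}) and (\ref{E2}), gives
$$e^{\lambda t/2}\lesssim D_0\quad\text{and}\quad1+D_j\lesssim e^{(\e-\lambda/2)j}D_0.$$
The first estimate shows that $D(\rho\phi_n)\to\infty$. Since $d(\psi_jX_0,\psi_{j+1}X_0)\leq2\e j+O(1)$, the second estimate and Lemma \ref{Delta} give
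$$\log\Delta(\rho\psi_{j+1})-\log\Delta(\rho\psi_j)\lesssim e^{4\e j}(1+D_j)\lesssim e^{-\lambda j/4}D_0.$$
Summing over $j$, we obtain $\log\Delta(\rho)-\log\Delta(\rho\phi_n)\lesssim D(\rho\phi_n)$. As $\Delta(\rho)>0$, this proves the proposition.
\end{proof}

\begin{corollary}\label{schottky}
Let $M_0$ be a nonempty multiloop. Among the multiloops $M\in\Mod\cdot M_0$ of $X_0$-length at most $R$, the proportion for which $\rho$ maps the fundamental group of each component of $S\sm|M|$ isomorphically onto a Schottky group tends to $1$ as $R\to\infty$.
\end{corollary}

\begin{proof}
Mirzakhani \cite{Mirzakhani} proved that the counting measure of $R^{-1}\Mod\cdot M_0$, divided by $R^{6g-6}$, converges to a positive multiple of $\mu$. Since $\UU_\rho$ is an open cone of full measure, the proportion of $M$ lying in $\UU_\rho$ tends to $1$. Apply Lemma \ref{U} (ii).
\end{proof}

{\it Remark:} The lift to $\SL(2,\C)$ is needed. In genus two, consider a non-elementary pentagon representation \cite{LeFils}. It extends to the orbifold group of the hyperelliptic quotient of $X_0$, and the extension kills the half-turn about a lift $x$ of a Weierstrass point. If $L$ is generic, this half-turn preserves the lift of $|L|$. It preserves no ideal triangle, so $x$ lies on a leaf. A map that is equivariant for the orbifold group folds this leaf in two. Hence no generic lamination is realized.

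\section{A description of holonomy fibers by lattices}\label{sLattice}

Let $\rho$ be non-elementary, and let $\nu$ be a maximal lamination that it realizes. We use the track and notation of \S\ref{sShear}, and we fix a norm on $W(\R)$. In this section, distances in $\TT$ near $\tau_\nu$ are measured in a Euclidean chart. By Theorem \ref{shearbend}, the set
$$\mathcal Z_\nu=\{w\in W(\R)\mid w\equiv\theta_\nu\bmod2\pi\}$$
is nonempty. It is a translate of the lattice $2\pi W(\Z)$. If $\nu=|L_0|$, then all weights of $L_0$ are positive, so $W(\R)$ is a chart of $\ML$ around $L_0$.

\begin{theorem}\label{lattice}
Suppose that $L_0\in\UU_\rho$ has maximal support $\nu$. For every small $\e>0$, there is an open cone $V\ni L_0$ with the following properties.
\begin{itemize}
\item[(i)] If $C\in\PP_\rho$ and $L(C)\in V$, then $\tau(C)$ is within $\e$ of $\tau_\nu$, and $L(C)$ is within $\e$ of $\mathcal Z_\nu$.
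\item[(ii)] If the closed $\e$-ball around $w\in\mathcal Z_\nu$ lies in $V$, then it contains $L(C)$ for exactly one $C\in\PP_\rho$.
\item[(iii)] There is $C_0\in\PP_\rho$ such that every $C\in\PP_\rho$ with $L(C)\in V$ is a $2\pi$-grafting of $C_0$ along a multiloop.
\end{itemize}
\end{theorem}

Part (iii) is an application of \cite{Baba15}. That paper also contains statements close to (i) and to the two lemmas below, which we prove directly in the form we need.

\begin{lemma}\label{continuity}
Let $\nu_n$ be maximal laminations converging to a maximal lamination $\nu$.
\begin{itemize}
\item[(i)] If $(\tau_n,\theta_n)\to(\tau,\theta)$ in $\TT\times W(\R/2\pi\Z)$, then the isometries (\ref{bend}) for $(\nu_n,\tau_n,\theta_n)$ converge to those for $(\nu,\tau,\theta)$. In particular $\Phi_{\nu_n}(\tau_n,\theta_n)\to\Phi_\nu(\tau,\theta)$.
\item[(ii)] If $\rho$ realizes $\nu$, then it realizes $\nu_n$ for large $n$, and $(\tau_{\nu_n},\theta_{\nu_n})\to(\tau_\nu,\theta_\nu)$.
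\end{itemize}
\end{lemma}

\begin{proof}
(i) Choose Fuchsian groups for $\tau_n$ converging to one for $\tau$, and let $x,y$ lie off the lift of $\nu$. The lamination meets $[x,y]$ in a set of length zero. So finitely many triangles cover $[x,y]$ up to an arbitrarily small length. Each of them is the limit of a triangle of $\nu_n$, and the corresponding angles converge by (W). Thus the corresponding factors of (\ref{bend}) converge. The distances of all other factors from the identity have a small sum, uniformly for large $n$.

(ii) By (i), $\Phi_\nu^{-1}\circ\Phi_{\nu_n}$ converges uniformly to the identity on a small closed ball around $(\tau_\nu,\theta_\nu)$. By Brouwer's fixed point theorem, it takes the value $(\tau_\nu,\theta_\nu)$ at points converging to the center. Since $\Phi_{\nu_n}$ is injective, these points are $(\tau_{\nu_n},\theta_{\nu_n})$.
\end{proof}

\begin{lemma}\label{separated}
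Suppose that $\rho$ realizes the maximal lamination $\nu$. Then there are $\e_0>0$ and a Hausdorff neighborhood $\mathcal N$ of $\nu$ with the following property. Let $C,C'\in\PP_\rho$, and suppose that each of $|L(C)|$ and $|L(C')|$ is contained in a maximal lamination of $\mathcal N$. If $\|L(C)-L(C')\|<\e_0$, then $C=C'$.
\end{lemma}

\begin{proof}
Otherwise there are $C_n\neq C_n'$ in $\PP_\rho$, whose bending laminations are contained in maximal laminations converging to $\nu$, such that $L(C_n)-L(C_n')\to0$ in $W(\R)$. By (\ref{hol}) and Lemma \ref{continuity}, both hyperbolic structures converge to $\tau_\nu$, and both pleated surfaces converge, triangle by triangle, to the pleated surface of $\rho$ along $\nu$. Conjugation by $\PSL(2,\C)$ acts freely and properly on non-elementary representations. So this convergence persists when we normalize all developing maps to have holonomy exactly $\rho$.

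We construct an isomorphism $C'_n\to C_n$ for large $n$. We drop the index $n$ and use the notation of \S\ref{sThurston}, with primes for $C'$.

{\it Step 1. Heights.}
Cover $\tau_\nu$ by finitely many open disks of a small radius $r$, no two of them tangent, and lift them to $\h^2$. On $\tau(C)$ and $\tau(C')$ we use the disks with the same radius and corresponding centers. For such a disk $O$, let $2O$ be the concentric disk of radius $2r$.

Equivariantly mark finitely many orbits of points off $\nu$, as follows. Mark a point in each disk and in each nonempty intersection of two disks. Also mark points $x_O^\pm\in2O$ that are separated by every leaf of $\nu$ meeting the closure of $O$. This is possible because those leaves are nearly parallel. For large $n$, each marked point has a single preimage in $\tilde C$ and in $\tilde C'$.

The disk $2O$ meets at most two sides of any ideal triangle, so the leaves meeting it are linearly ordered. Define the {\it height} $y\colon\kappa^{-1}(2O)\to\R$ as the signed bending measure from a marked point of $O$, extended across the fibers of $\kappa$ by the angle through which $\mathbf n$ turns. It is continuous and has connected level sets, so the preimages of intervals are connected. Define $y'$ for $C'$ in the same way. By (W), $y-y'$ tends to zero at each marked point of $2O$.

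By the estimate following (\ref{bend}), the vector $\mathbf n(x)$ is, up to an error $O(r)$, the normal at the chosen marked point rotated by the angle $y(x)$ about a leaf meeting $2O$. The error does not depend on the size of $y$. The same holds for $\mathbf n'$, and the two pleated surfaces have the same limit. Therefore, if $r$ is small and $n$ is large, then
\begin{equation}\label{close}
|y(x)-y'(x')|<r\quad\text{implies}\quad f'(x')\in f(\mathcal D(x)),
\end{equation}
because $\mathbf n(x)$ and $\mathbf n'(x')$ are then close.

{\it Step 2. The isomorphism.}
Let $x'\in\kappa'^{-1}(O)$. Its height lies between $y'(x_O^-)$ and $y'(x_O^+)$. So the set of $x\in\kappa^{-1}(2O)$ with $|y(x)-y'(x')|<r$ is nonempty, and it is connected. For such $x$, use (\ref{close}) to define
$$k_O(x')=(f|_{\mathcal D(x)})^{-1}(f'(x')).$$
This point varies continuously with $x$ in a discrete fiber of $f$, so it does not depend on $x$. Thus $k_O$ is continuous, and $f\circ k_O=f'$.

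If two disks $O_1,O_2$ meet, then $k_{O_1}$ and $k_{O_2}$ agree at a marked point of $O_1\cap O_2$, since for both we can take $x$ to be that point. They are lifts of $f'$ through the local homeomorphism $f$, so they agree on the connected set $\kappa'^{-1}(O_1\cap O_2)$. Hence the maps $k_O$ combine into an equivariant projective map $\tilde C'\to\tilde C$. It descends to a covering $C'\to C$ that induces the identity on $\Gamma$. So $C=C'$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
As the cone $V$ shrinks to the ray through $L_0$, all maximal laminations containing the support of some $L\in V$ converge to $\nu$. So (i) follows from (\ref{hol}) and Lemma \ref{continuity} (ii). Uniqueness in (ii) follows from Lemma \ref{separated}, once $2\e<\e_0$.

For existence, let $\Omega$ be the product of the closed $\e$-balls around $\tau_\nu$ and $w$. Its reduction modulo $2\pi$ is a compact neighborhood of $(\tau_\nu,\theta_\nu)$ that does not depend on $w$. By (\ref{hol}) and Lemma \ref{continuity} (i), we can therefore choose $V$, independently of $w$, so that $\Phi_\nu^{-1}(\Hol(\tau,L))$ is defined on $\Omega$ and is within $\e$ of $(\tau,L\bmod2\pi)$ in each factor. It lifts to a continuous map $\Psi\colon\Omega\to\TT\times W(\R)$ within $\e$ of the identity. The map $x\mapsto x-\Psi(x)+(\tau_\nu,w)$ takes $\Omega$ into itself, and so it has a fixed point. There $\Psi=(\tau_\nu,w)$, which means that the holonomy is $\rho$.

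For (iii) we use \cite[Theorem B]{Baba15}, in the uniform version stated after it. For each compact $K\subset\TT$ there is an angle $\vartheta>0$ with the following property. Let $C_1,C\in\PP_\rho$ with $\tau(C_1)\in K$, and suppose that $L(C_1)$ and $L(C)$ cross only at angles less than $\vartheta$ on $\tau(C_1)$. Then $C$ is a grafting, along a multiloop, of the structure $C_0$ obtained from $C_1$ by reducing the weights of the closed leaves of $L(C_1)$ modulo $2\pi$. Take $K$ to be the closed $\e$-ball around $\tau_\nu$, and shrink $V$ so that the angle condition holds for any two of its members. Then let $C_1$ be any structure given by (ii).
\end{proof}

\section{The proof of the main theorem}

\begin{theorem}\label{main}
Let $\rho$ be the holonomy of a projective structure on $S$. Then almost every $L\in\ML$ is realized by a unique $\rho$-equivariant pleated surface, and
$$\lim_{R\to\infty}\frac{1}{R^{6g-6}}\sum_{C\in\PP_\rho}\chi\Big(\tau(C),\frac{L(C)}{2\pi R}\Big)=\int_{\ML}\chi(\tau_\rho(L),L)\,d\mu(L)$$
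for every compactly supported continuous function $\chi$ on $\TT\times\ML$.
\end{theorem}

\begin{proof}
Let $\mathcal G$ be the set of $L\in\UU_\rho$ with maximal support. It has full measure by Theorem \ref{realized}, so the first assertion follows from Theorem \ref{shearbend}. Let $\eta_R$ be the measure on $\TT\times\ML$ with mass $R^{6-6g}$ at $(\tau(C),L(C)/2\pi R)$ for each $C\in\PP_\rho$.

Fix a compact set $K\subset\TT$, and consider the maximal laminations $\nu$ that are realized by $\rho$ with $\tau_\nu\in K$. They form a compact set in the Hausdorff topology. Indeed, a limit of maximal laminations is maximal, and since $K\times W(\R/2\pi\Z)$ is compact, Lemma \ref{continuity} (i) shows that the limit belongs to the set. Cover this set by finitely many of the neighborhoods given by Lemma \ref{separated}.

By (\ref{hol}), the structures $C\in\PP_\rho$ with $\tau(C)\in K$ then fall into finitely many families. In each family, the laminations $L(C)$ are carried by one track, and their weight vectors are uniformly separated. Comparing the volumes of disjoint balls around these vectors, we get
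\begin{equation}\label{upper}
\limsup_{R\to\infty}\eta_R(K\times A)\leq c_K\,\mu(A)
\end{equation}
for every compact $A\subset\ML$. Hence every sequence $R\to\infty$ has a subsequence along which $\eta_R$ converges, against compactly supported functions, to a measure $\eta$. By (\ref{upper}), $\eta(\TT\times A)=0$ whenever $\mu(A)=0$. In particular $\eta$ is concentrated on $\TT\times\mathcal G$.

Let $L_0\in\mathcal G$, and let $V$ be a cone given by Theorem \ref{lattice}. By (i) and (ii) of that theorem, the laminations $L(C)\in V$ correspond bijectively, away from the boundary of $V$ and up to a bounded error, to the points of a translate of $2\pi W(\Z)$. Moreover their coordinates $\tau(C)$ stay within $\e$ of $\tau_\rho(L_0)$. Since $W(\Z)$ has covolume one, the restriction of $\eta$ to $\TT\times V$ projects to $\mu|_V$. These cones cover $\mathcal G$, so $\eta$ projects to $\mu$.

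Letting $\e\to0$, we also see that the support of $\eta$ meets $\TT\times\{L_0\}$ only in $(\tau_\rho(L_0),L_0)$. Therefore $\eta$ is the image of $\mu$ under $L\mapsto(\tau_\rho(L),L)$. This limit does not depend on the subsequence, and the theorem follows.
\end{proof}

\end{document}
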